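# Skyrmion bags: minimizers of every large negative degree for the planar chiral magnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the standard energy of a two-dimensional easy-axis ferromagnet with Dzyaloshinskii–Moriya interaction. On the whole plane, minimizers were known to exist only in degrees 0 and 1. We prove that, for every subcritical interaction strength, a minimizer exists in every sufficiently negative degree $-n$. We also find the minimal energy to second order and the limiting shape. The minimizer is a round domain wall of radius about $\sqrt n\log n$, filled with reversed skyrmions.

## 1. Introduction

Write $m=(m',m_3)$ and let $\mathcal A=\{m:\mathbb R^2\to\mathbb S^2:\ m+e_3\in H^1\}$. For $\kappa>0$ set
$$E(m)=\int_{\mathbb R^2}\big(|\nabla m|^2+|m'|^2-2\kappa\,m'\cdot\nabla m_3\big),\qquad \deg m=\frac1{4\pi}\int_{\mathbb R^2} m\cdot(\partial_1m\times\partial_2m),$$
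$$\mathcal E(d)=\inf\{E(m):\ m\in\mathcal A,\ \deg m=d\}.$$
The energy is unbounded below for $\kappa>4/\pi$. For $\kappa<4/\pi$, a basic question is whether $\mathcal E(d)$ is attained for any $d\ne0,1$. Rybakov and Kiselev [RK] and Foster et al. [Fo] found stable states of such degrees numerically. They are called skyrmion bags.

### Previous results

- **Degree one.** Existence was proved by Melcher [Me] for a model with an applied field, and by Bernand-Mantel, Muratov and Simon [BMS] for $E$ with $\kappa<1/\sqrt2$. Di Fratta, Muratov, Simon and Slastikov [DMSS] recently proved existence, uniqueness and radial symmetry for all $\kappa<4/\pi$. Duan [Du] and Li [Li] proved analogous results with an applied field.
- **Bounded domains.** Muratov, Simon and Slastikov [MSS] obtained minimizers of degree $d\ge2$ on suitable bounded domains, for small $\kappa$. They leave aside the splitting problem that arises on $\mathbb R^2$.
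- **A special potential.** For a quartic potential with Bogomol'nyi structure there are explicit solutions at one critical coupling [BRS]. Below that coupling, the only minimizers are the constant and the single skyrmion [IMRS].

To my knowledge, no minimizer of $E$ on the plane was known for any $d\neq0,1$ and any $\kappa$. The authors of [DMSS] observe that such minimizers, "if they exist at all in the whole plane", cannot be equivariant.

### New results

**Theorem 1.** For every $0<\kappa<4/\pi$ there is $n_0(\kappa)$ such that $\mathcal E(-n)$ is attained for every integer $n\ge n_0(\kappa)$.

Let $m_*$ be the radial minimizer of degree one, and let $\Sigma=-m_*$ be the *reversed skyrmion*. Define $R_n$ by
$$\pi R_n^2=\frac{\sqrt3}{8}\,n\log^2n .$$

**Theorem 2.** Let $0<\kappa<4/\pi$. The line tension $\tau$ defined in (5.1) satisfies $0<\tau\le4-\pi\kappa$. As $n\to\infty$, the following hold, where $m_n$ is any minimizer of degree $-n$.

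1. $\mathcal E(-n)=n\,\mathcal E(1)+2\pi\tau R_n+o(R_n)$.
2. For suitable $x_n\in\mathbb R^2$, we have $m_n(x_n+R_n\,\cdot)-(2\cdot 1_{B_1}-1)e_3\to0$ in $L^2(\mathbb R^2)$.
3. For each $\varepsilon>0$ there are at least $(1-\varepsilon)n$ points $z$, at mutual distances at least $(\frac12-\varepsilon)\log n$, such that $m_n(z+\cdot)\to\Sigma$ in $L^2_{\rm loc}$, uniformly in $z$.

Both the sign and the largeness of the degree are needed in Theorem 1.

**Proposition 3.** Let $0<\kappa<4/\pi$. Then $\mathcal E(d)$ is not attained for $d\ge2$. If $1\le n\le(4-\pi\kappa)/(2\kappa^2)$, then $\mathcal E(-n)=8\pi n$ and it is not attained.

The first assertion is a direct consequence of the known calibration for degree one. I do not determine the optimal $n_0$ or the exact value of $\tau$.

### Method

The guiding idea comes from Pomponio and Ruiz [PR], who studied a gauged Schrödinger equation. There, a ring of large radius $\rho$ has energy $2\pi\rho$ times a one-dimensional limit energy. The sign of the limit energy decides coercivity, and cut-off arguments show that large minimizing configurations must contain such a ring.

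Here the one-dimensional wall energy is $4-\pi\kappa$, and its positivity gives coercivity. We apply the ring principle, without radial symmetry, to the *excess* $E-n\mathcal E(1)$. One ring can enclose $n$ reversed skyrmions at an excess cost $2\pi\tau R_n=o(n)$, and we prove that nothing does better. Splitting into two rings is then too expensive.

The calibration in Section 2 is due to [Du] and [DMSS]. We rederive it because we need quantitative information at infinity. Strict subadditivity as a route to compactness is due to Lions [Lio]. Lin and Yang [LY] used sublinear energy growth to obtain solitons in the Faddeev model.

We use standard facts on sets of finite perimeter [Ma]. We also use Thue's theorem [FT] in this form: a disc of radius $\Lambda\ell$ contains at most $(1+o(1))\frac{2\pi}{\sqrt3}\Lambda^2$ points at mutual distances at least $\ell$, as $\Lambda\to\infty$.

## 2. The excess energy

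Fix $0<\kappa<4/\pi$. Constants $c,C>0$ may depend on $\kappa$. Let $e(m)$ be the integrand of $E$, and put
$$D(m)=\int\big(|\nabla m|^2+|m'|^2\big),\qquad J=-m\cdot(\partial_1m\times\partial_2m),\qquad N(m)=\frac1{4\pi}\int J=-\deg m .$$
We call $N$ the *charge*. Notation such as $D(m;V)$ restricts the integral to $V$. The $r$-neighbourhood of $V$ is denoted $V^r$.

Smooth maps equal to $-e_3$ outside a compact set are dense in $\mathcal A$ (see [SU, Me]). Hence, if $m$ or $-m$ belongs to $\mathcal A$, then $N(m)\in\mathbb Z$ and
$$\int\psi(m)J=N(m)\int_{\mathbb S^2}\psi\qquad\text{for all }\psi\in C(\mathbb S^2).\tag{2.1}$$
Since $|\nabla m_3|\le|m'||\nabla m|$, the sharp $W^{1,1}$ Sobolev inequality gives, for $m\in\mathcal A$,
$$\int(1+m_3)^2\le\frac1{4\pi}\int|m'|^2\int|\nabla m|^2.\tag{2.2}$$

### An algebraic identity

Where $m\ne\pm e_3$, write $m=(s\nu,-\cos\theta)$ with $0<\theta<\pi$, $s=\sin\theta$ and $|\nu|=1$. Put
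$$M=\begin{pmatrix}\partial_\nu\theta&\partial_{\nu^\perp}\theta\\ \nu^\perp\cdot\partial_\nu m'&\nu^\perp\cdot\partial_{\nu^\perp}m'\end{pmatrix}.$$
Then
$$|\nabla m|^2=|M|^2,\quad J=\det M,\quad m'\cdot\nabla m_3=s^2M_{11},\quad \operatorname{div}(F(\theta)\nu)=F'M_{11}+\frac FsM_{22}.$$
On $\{m=\pm e_3\}$ we have $\nabla m=0$ almost everywhere. All these quantities are invariant under simultaneous rotation of $x$ and $m'$. This is what rotating a map means below.

Suppose that functions $\alpha,\beta,g,F$ of $\theta$ satisfy
$$\alpha+g\beta=\kappa s^2-F',\qquad \beta+g\alpha=-F/s,\qquad \alpha^2+\beta^2+2g\alpha\beta=s^2.\tag{2.3}$$
With $A=\operatorname{diag}(\alpha,\beta)$, direct expansion gives
$$e(m)+2gJ+2\operatorname{div}(F\nu)=|M-A|^2+2g\det(M-A)\ge(1-|g|)\,|M-A|^2.\tag{2.4}$$
If $|F|\le Cs^2$, $|F'|\le Cs$ and $D(m)<\infty$, then $F\nu\in W^{1,1}(\mathbb R^2)$, so the divergence integrates to zero.

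### The flat wall

For the value $\kappa=4/\pi$, take
$$\alpha=s,\qquad \beta=0,\qquad F=\int_0^\theta\Big(\frac4\pi\sin^2t-\sin t\Big)dt,\qquad g=-F/s^2.$$
Then (2.3) holds and $F(\pi-\theta)=-F(\theta)$. On $[0,\pi/2]$ we have $|F|\le1-\cos\theta\le s^2$. Thus $|g|\le1$ and $\int_{\mathbb S^2}g=0$, and (2.4) shows that $E\ge0$ when $\kappa=4/\pi$. Since $E$ is affine in $\kappa$, for our fixed $\kappa$ we obtain
$$E(m)\ge\Big(1-\frac{\pi\kappa}4\Big)D(m)\qquad(m\in\mathcal A).\tag{2.5}$$

### The skyrmion

We use the following result from [DMSS, Theorem 1.1 and Section 2]. The infimum $\mathcal E(1)$ is attained by a smooth map $-\Sigma$, where
$$\Sigma(x)=\Big(\frac xr\sin\Theta(r),\,-\cos\Theta(r)\Big),\qquad r=|x|.$$
Here $\Theta\in C^\infty[0,\infty)$, $\Theta(0)=0$, $\Theta(\infty)=\pi$, $\Theta'>0$ on $[0,\infty)$, and
$$\Theta''+\Theta'/r=(1+r^{-2})\sin\Theta\cos\Theta+\kappa\sin^2\Theta/r.\tag{2.6}$$
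In particular, $\Sigma$ is a diffeomorphism from $\mathbb R^2$ onto $\mathbb S^2\setminus\{e_3\}$, and $N(\Sigma)=1$. Note that $\Sigma\notin\mathcal A$, because $\Sigma$ tends to $+e_3$ at infinity.

From now on, identify functions of $r$ and of $\theta$ through $\theta=\Theta(r)$, and set
$$\alpha=\Theta',\qquad\beta=\frac sr,\qquad g=\frac{s^2-\alpha^2-\beta^2}{2\alpha\beta},\qquad F=\frac r2(\alpha^2-\beta^2-s^2).$$
The last two equations of (2.3) are immediate. By (2.6),
$$\frac{dF}{dr}=\kappa s^2\alpha-\tfrac12(\alpha^2+s^2-\beta^2)=\alpha(\kappa s^2-\alpha-g\beta),$$
which is the first equation.

**Lemma 2.1.** We have $|g|<1$ on $(0,\pi)$, with $g(0+)=-1$ and $g(\pi-)=-\frac12$. Also $|F|\le Cs^2$ and $|F'|\le Cs$. As $r\to\infty$, each of $s,\alpha,\beta$ equals $e^{-r+o(r)}$.

*Proof.* Let $p=\Theta'/s>0$. By (2.6),
$$p'=(1+r^{-2}-p^2)\cos\Theta+(\kappa s-p)/r .$$
At infinity the right side is $p^2-1+o(1)(1+p^2)$. If $p\ge1+\varepsilon$ at a sufficiently large $r$, then $p$ blows up. If $p\le1-\varepsilon$ there, then $p$ reaches zero. Hence $p\to1$. Since $(\log s)'=p\cos\Theta$, the decay rates follow.

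Let $q_\pm=p\pm1/r$. At the origin $\Theta''(0)=0$, so $q_-=O(r)$ and $q_+\to\infty$. The functions $v_1=1-q_-$, $v_2=q_+-1$ and $v_3=1+q_-$ satisfy
$$1+g=\frac{r\,v_1v_3}{2p},\qquad 1-g=\frac{r\,v_2(v_2+2)}{2p}.$$
They solve $v_i'+a_iv_i=b_i/r$, where
$$\begin{aligned}a_1&=(1+q_-)\cos\Theta+\tfrac{1+2\cos\Theta}r,& b_1&=2\cos\Theta+1-\kappa s,\\ a_2&=(1+q_+)\cos\Theta+\tfrac{1-2\cos\Theta}r,& b_2&=2\cos\Theta-1+\kappa s,\\ a_3&=(q_--1)\cos\Theta+\tfrac{1+2\cos\Theta}r,& b_3&=2\cos\Theta+1+\kappa s.\end{aligned}$$
The functions $(2\cos\theta\pm1)/\sin\theta$ decrease strictly from $+\infty$ to $-\infty$. So each $b_i$ changes sign once, from positive to negative. Thus $v_i\exp\int_1^ra_i$ first increases and then strictly decreases.

This function is positive near $0$. For $i=3$ it is positive near infinity. For $i=1,2$ it tends to $0$ at infinity, because $a_i\to-2$. Hence all $v_i$ are positive, and $|g|<1$.

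Moreover,
$$rv_1(r)=-\int_r^\infty\frac rt\,b_1(t)\,e^{\int_r^ta_1}\,dt\longrightarrow\frac12\qquad(r\to\infty),$$
so $g(\pi-)=-\frac12$. At the origin $1+g=O(r^2)$. Therefore
$$\frac{\alpha+g\beta}s=q_-+\frac{1+g}r\qquad\text{and}\qquad\frac{\beta+g\alpha}s=-q_-+(1+g)p$$
are bounded. By (2.3), this gives the bounds on $F$ and $F'$. ∎

Define the *excess*
$$X(m)=\int Q,\qquad Q=|M-A|^2+2g\det(M-A)\ge0,$$
with $Q=0$ on $\{m=\pm e_3\}$. By (2.4),
$$Q=|\nabla m|^2+2gJ+|m'|^2+O(|m'||\nabla m|).\tag{2.7}$$
In particular $X(m;V)\le CD(m;V)$. If $m$ or $-m$ lies in $\mathcal A$, integrating (2.4) gives
$$E(m)=\mu N(m)+X(m),\qquad \mu:=-2\int_{\mathbb S^2}g<8\pi.\tag{2.8}$$
Since $X(\Sigma)=0$ and $E(-m)=E(m)$, we have $\mu=\mathcal E(1)$. This is positive by (2.5).

### Three local estimates

Put $y=\Sigma^{-1}(m)\in\mathbb R^2\cup\{\infty\}$. Where $m\ne\pm e_3$, the matrix of $\nabla y$ in the frame $(\nu,\nu^\perp)$ is $A^{-1}M$. Hence
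$$Q\ge W(|y|)\,|\nabla y-\mathrm{Id}|^2,\qquad W:=(1-|g|)\min(\alpha,\beta)^2.\tag{2.9}$$
The weight $W$ is continuous and positive on $(0,\infty)$, and $W(r)=e^{-2r+o(r)}$ at infinity.

Fix $\varphi\in C_c^\infty(B_2\setminus\overline B_1)$ with $\varphi\ge0$ and $\int\varphi=1$. Note that $\varphi(y)\le C|m'|^4$. By (2.1) and (2.9), for $m\in\mathcal A$,
$$N(m)=\int\varphi(y)\det\nabla y,\qquad \varphi(y)\,|\det\nabla y-1|\le C\big(Q+\sqrt{\varphi(y)Q}\big).\tag{2.10}$$

Finally, for bounded $V$ and $m\in\mathcal A$,
$$D(m;V)\le CX(m;V^1)+C\int_{V^1}|m'|^2.\tag{2.11}$$
To prove this, note that $g$ is continuous on $\mathbb S^2$ with mean $-\mu/8\pi\in(-1,0)$. So there is a smooth $\tilde g$ of mean zero with $\|g-\tilde g\|_\infty<1$. Write $\tilde g\,d\mathrm{vol}=d\sigma$. After subtracting an exact form, the smooth one-form $\sigma$ vanishes at both poles. For a cut-off function $\zeta\ge0$, integration by parts gives
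$$\Big|\int\zeta^2\tilde g(m)J\Big|\le C\int\zeta|\nabla\zeta||m'||\nabla m|.$$
Together with (2.7) and $2|J|\le|\nabla m|^2$, this yields
$$c\int\zeta^2|\nabla m|^2\le\int\zeta^2Q+C\int\zeta(\zeta+|\nabla\zeta|)|m'||\nabla m|.$$
Young's inequality gives (2.11).

## 3. Gluing and splitting

**Lemma 3.1 (gluing).** Partition the plane into at most three sets $P_i$ with bounded boundaries, and let $G_i=(\partial P_i)^1$. Given $u_i\in H^1_{\rm loc}(\mathbb R^2;\mathbb S^2)$, put
$$\mathrm{Err}=\sum_iD(u_i;G_i)+\sum_{i,j}\int_{G_i\cap G_j}|u_i-u_j|^2 .$$
Then there is $u\in H^1_{\rm loc}(\mathbb R^2;\mathbb S^2)$ with $u=u_i$ on $P_i\setminus G_i$ and $D(u;\bigcup_i G_i)\le C\,\mathrm{Err}$.

In particular, each of $E,X,N$ evaluated at $u$ differs by $O(\mathrm{Err})$ from the sum of its values on the pieces $(u_i;P_i)$.

*Proof.* We use the projection of Hardt, Kinderlehrer and Lin [HKL]. Let $\zeta_i$ be $1_{P_i}$ convolved with a fixed mollifier supported in $B_{1/2}$. Put $v=\sum\zeta_iu_i$ and $G=\bigcup G_i$. Then $|v|\le1$ and
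$$\int_G\big(|\nabla v|^2+|v'|^2+(1-|v|)^2\big)\le C\,\mathrm{Err}.$$
For $a\in\mathbb R^3$ with $|a|<\frac12$, let $\Pi_a(v)$ be the point where the ray from $a$ through $v$ meets $\mathbb S^2$. We have
$$|D\Pi_a(v)|\le C/|v-a|,\qquad|\Pi_a(v)-v|\le C(1-|v|).$$
The integral $\int_{|a|<1/2}|v-a|^{-2}\,da$ is bounded uniformly in $v$. Also, for almost every $a$, the map $v$ omits $a$ on almost every coordinate line. By Fubini's theorem, $u=\Pi_a(v)$ has the required properties for some $a$. ∎

For $n\in\mathbb Z$ let
$$\delta(n)=\inf\{X(m):\ m\in\mathcal A,\ N(m)=n\},\qquad f(n)=\mathcal E(-n)=\mu n+\delta(n).$$
Placing compactly supported configurations far apart shows that $f$ and $\delta$ are subadditive. Shrinking a truncated harmonic map of degree $\pm1$ gives $f(\pm1)\le8\pi$. Hence
$$f(0)=0,\qquad|f(n)-f(k)|\le8\pi|n-k|.\tag{3.1}$$
In particular, $\delta$ is Lipschitz. Applying (2.8) to $-m$ gives
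$$\delta(k)\ge2\mu|k|\qquad(k<0).\tag{3.2}$$
We also use Ladyzhenskaya's inequality on unit squares $T$:
$$\int_T|m'|^4\le C\,D(m;T)\int_T|m'|^2.\tag{3.3}$$

**Lemma 3.2 (splitting).** If $f(n)<8\pi|n|$, there is $k\ne0$ such that $f(k)$ is attained and $\delta(n)=\delta(k)+\delta(n-k)$.

*Proof.* Let $m_j$ be a minimizing sequence of charge $n$. By (2.5) and (2.2), $m_j+e_3$ is bounded in $H^1$.

Suppose that $\sup_T\int_T|m_j'|^2\to0$ along a subsequence. By (3.3) and $|m'\cdot\nabla m_3|\le|m'|^2|\nabla m|$, the $\kappa$-term of the energy tends to zero. Since $|\nabla m|^2\ge2|J|$, we get $f(n)\ge8\pi|n|$, contrary to the assumption. So, after translating and passing to a subsequence, $m_j$ converges weakly to a nonconstant $m\in\mathcal A$. Let $k=N(m)$.

Fix $\varepsilon>0$. By the pigeonhole principle, there are a radius $R$ and a further subsequence such that
$$D(m;\mathbb R^2\setminus B_R)\le\varepsilon,\qquad\|m_j+e_3\|_{H^1(B_{R+1}\setminus B_{R-1})}^2\le\varepsilon.$$
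Put $\Delta_j=N(m_j;B_R)-N(m;B_R)$. The two integrals
$$\int_{B_R}\big(|\nabla m|^2\pm2J\big)=\int_{B_R}|\partial_1m\pm m\times\partial_2m|^2$$
are weakly lower semicontinuous, and the lower order terms converge on $B_R$. Therefore
$$E(m_j;B_R)\ge E(m;B_R)+8\pi|\Delta_j|-o(1).$$
Now glue $-e_3$ on $B_R$ to $m_j$ outside. The resulting charge is within $|\Delta_j|+C\varepsilon$ of $n-k$. By (3.1),
$$E(m_j;\mathbb R^2\setminus B_R)\ge f(n-k)-8\pi|\Delta_j|-C\varepsilon.$$
Adding these inequalities and letting $\varepsilon\to0$ gives
$$f(n)\ge E(m)+f(n-k)\ge f(k)+f(n-k)\ge f(n).$$
So equality holds throughout. Since $E(m)>0=f(0)$, we have $k\ne0$. ∎

## 4. Maps of small excess

**Lemma 4.1 (rigidity).** Let $U$ be an open disc or rectangle, and suppose $X(m_j;U)\to0$. Then a subsequence converges in $L^2(U)$ to $e_3$, to $-e_3$, or to $\Sigma(\cdot-z)$ for some $z\in\mathbb R^2$.

*Proof.* Let $\psi\in C^\infty(\mathbb R^2)$ be constant near $0$ and constant near $\infty$. By (2.9),
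$$\nabla[\psi(y_j)]-(\nabla\psi)(y_j)\to0\quad\text{in }L^2(U).$$
So $\psi(y_j)$ is bounded in $H^1(U)$. Countably many such $\psi$ separate the points of $\mathbb R^2\cup\{\infty\}$. Hence a subsequence of $m_j$ converges almost everywhere to some map $m$, and $\nabla[\psi(y)]=(\nabla\psi)(y)$ for every such $\psi$.

Each $\psi(y)$ is therefore Lipschitz. So $m$ is continuous, and $\nabla y=\mathrm{Id}$ on the open set $\{m\ne\pm e_3\}$. If this set is empty, then $m\equiv e_3$ or $m\equiv-e_3$. Otherwise $y=x-z$ on one of its components. By continuity this component is relatively closed in the connected set $U\setminus\{z\}$. Thus $m=\Sigma(\cdot-z)$. ∎

In particular, a map on $\mathbb R^2$ with zero excess is constant or a translate of $\Sigma$. It follows that
$$\delta(n)>0\qquad(n\ge1).\tag{4.1}$$
Indeed, if $\delta(n)=0$, then $f(n)=\mu n<8\pi n$. Lemma 3.2 then produces a nonconstant map in $\mathcal A$ with zero excess. This is impossible because $\Sigma\notin\mathcal A$.

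### The interior of the bag

Let $K=1+\|\Sigma-e_3\|^2_{L^2}$. By Lemma 4.1, for every rectangle $P$ there is $\eta_P>0$, depending only on its side lengths, such that
$$X(m;P)\le\eta_P\quad\Longrightarrow\quad\min_\pm\int_P|m\mp e_3|^2\le K.\tag{4.2}$$
Tile the plane by squares of side $h=\sqrt K$, called *cells*. Let $\Omega(m)$ be the union of the cells on which $\int m_3>0$. Put $\bar m=e_3$ on $\Omega(m)$ and $\bar m=-e_3$ elsewhere.

On every cell, $\int|m+\bar m|^2\ge2h^2>K$. By (4.2), two adjacent cells separated by an edge of $\partial\Omega(m)$ therefore carry excess at least $c$. Thus
$$\#\{\text{edges of }\partial\Omega(m)\text{ meeting }V\}\le CX(m;V^{3h}).\tag{4.3}$$
If $t$ is the mean of $m_3$ on a cell, then $|m_3-\bar m_3|\le2|m_3-t|+|m'|$ on that cell. Poincaré's inequality gives
$$\int_V|m-\bar m|^2\le CD(m;V^{3h}).\tag{4.4}$$

### Repulsion

Call $z$ a *centre* of $m$ if $\|m-\Sigma(\cdot-z)\|_{L^2(B_3(z))}\le\eta_0$. We fix $\eta_0$ so small that this implies $|y(x)-(x-z)|<\frac14$ on $B_3(z)$, outside a set of area at most $\frac14$.

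**Lemma 4.2.** If $z_1,z_2$ are centres with $2\le|z_1-z_2|\le\ell$, then
$$X(m;B_{2\ell}(z_1))\ge\gamma(\ell):=\frac1{32\ell}\min_{[1/2,\;\ell/2+3]}W .$$
Moreover, $\gamma(\ell)=e^{-\ell+o(\ell)}$ as $\ell\to\infty$.

*Proof.* We may assume $z_1=0$ and $z_2=(l,0)$ with $2\le l\le\ell$. For a set of heights $t\in(1,2)$ of measure at least $\frac12$, the following hold:

- $m$ is absolutely continuous on the line $x_2=t$;
- some point of $(0,1)\times\{t\}$ satisfies $|y-x|<\frac14$;
- some point of $(l-1,l)\times\{t\}$ satisfies $|y-x+z_2|<\frac14$.

At the midpoint $(l/2,t)$, the inequalities $|y-x|\le\frac12$ and $|y-x+z_2|\le\frac12$ cannot both hold. Suppose the first fails; the other case is symmetric. Move right from the first good point until $|y-x|$ first equals $\frac12$.

On this segment $\frac12\le|y|\le\ell/2+3$ and $\int|\partial_1(y-x)|\,dx_1\ge\frac14$. By (2.9) and Cauchy–Schwarz, $\int Q\,dx_1\ge2\gamma(\ell)$. Integrating in $t$ proves the bound. The asymptotics of $\gamma$ follow from those of $W$. ∎

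**Lemma 4.3 (packing).** Let $m_n\in\mathcal A$ satisfy $N(m_n)=n\to\infty$ and $X(m_n)\le CR_n$. Fix a small $\varepsilon>0$ and put $\ell=(\frac12-\varepsilon)\log n$. For large $n$ there is a set $Z_n$ of at least $(1-C\varepsilon)n$ points, at mutual distances at least $\ell$, such that for every fixed $\rho$,
$$\max_{z\in Z_n}\Big(X(m_n;B_\rho(z))+\|m_n-\Sigma(\cdot-z)\|_{L^2(B_\rho(z))}\Big)\to0.\tag{4.5}$$
Moreover, $\liminf|\Omega(m_n)|/R_n^2\ge\pi$.

*Proof.* By (2.5) and (2.8), $D(m_n)\le Cn$. Then (2.10) gives $\int\varphi(y_n)=n+o(n)$.

Tile the plane by unit squares $T$ with midpoints $x_T$. Call $T$ *quiet* if $X(m_n;B_{2\ell^2}(x_T))<\gamma(\ell)$. Call $T$ *active* if $\int_T|m_n'|^2\ge\varepsilon$. The number of squares that are not quiet is at most
$$C\ell^4R_n/\gamma(\ell)=n^{1-\varepsilon+o(1)}.$$
By (3.3), the inactive squares contribute at most $C\varepsilon n$ to $\int\varphi(y_n)$. So the quiet active squares contribute at least $(1-C\varepsilon)n$.

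Choose $\rho_0\ge3h+3$ with $\int_{|x|>\rho_0-1}|\Sigma'|^2<\varepsilon$, where $\Sigma'$ is the in-plane part of $\Sigma$. By Lemma 4.1, each quiet active square has a point $z_T$ with $|z_T-x_T|\le\rho_0$ and
$$\|m_n-\Sigma(\cdot-z_T)\|_{L^2(B_{3\rho_0}(x_T))}=o(1),$$
uniformly in $T$. Indeed, activity excludes both the constant limits and the translates of $\Sigma$ centred farther away. Lemma 4.1 on larger discs then gives (4.5) for these points.

Let $Z_n$ be a maximal $2$-separated subset of the points $z_T$. The discs $B_{2\rho_0}(z)$, $z\in Z_n$, cover all quiet active squares. On each of these discs $\int\varphi(y_n)=1+o(1)$. Hence $\#Z_n\ge(1-C\varepsilon)n$. By Lemma 4.2 and quietness, $Z_n$ is $\ell$-separated.

Let $z\in Z_n$. By (4.3), the disc $B_{\ell^2}(z)$ does not meet $\partial\Omega(m_n)$. The cell containing $z$ satisfies $\int|m_n-e_3|^2\le K$, so it lies in $\Omega(m_n)$. Thus $B_{\ell^2}(z)\subset\Omega(m_n)$. By Thue's theorem,
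$$\pi\ell^4\,\#Z_n=\int_{\Omega(m_n)}\#\big(Z_n\cap B_{\ell^2}(x)\big)\,dx\le(1+o(1))\frac{2\pi}{\sqrt3}\,\ell^2\,|\Omega(m_n)|.$$
So $|\Omega(m_n)|\ge(1-C\varepsilon)\frac{\sqrt3}8n\log^2n$ for large $n$. Let $\varepsilon\to0$. ∎

## 5. The line tension

Fix a smooth nondecreasing function $\vartheta$ equal to $0$ on $(-\infty,-1]$ and to $\pi$ on $[1,\infty)$. Let
$$u_0(x)=(0,\sin\vartheta(x_2),-\cos\vartheta(x_2)),\qquad S_L=(-L/2,L/2)^2.$$
Define
$$\tau=\inf\Big\{\frac{X(u;S_L)}L:\ L\ge4,\ u\in H^1(S_L;\mathbb S^2),\ u=u_0\text{ on }\partial S_L\Big\}.\tag{5.1}$$

To see that $\tau>0$, extend a competitor periodically in $x_1$, and by $\pm e_3$ above and below. Every column of cells then contains an edge of $\partial\Omega(u)$. Applying (4.3) over many periods gives $X(u;S_L)\ge cL$.

For the upper bound, take a flat wall $(0,\sin\theta(x_2),-\cos\theta(x_2))$ in which $\theta$ rises from $0$ to $\pi$ on a bounded interval. It has $J=0$. By (2.4), its excess per unit length is $\int(\theta'^2+\sin^2\theta)\,dx_2-\pi\kappa$, and the infimum of this quantity is $4-\pi\kappa$. Gluing such a wall to $u_0$ near $\partial S_L$ costs $O(1)$ as $L\to\infty$. Hence $\tau\le4-\pi\kappa$.

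**Proposition 5.1.** Let $U$ be open, $L_j\to\infty$, $m_j\in\mathcal A$ and $X(m_j;L_jU)\le CL_j$.

(a) For every $V\Subset U$, we have $D(m_j;L_jV)=o(L_j^2)$.

(b) If $m_j(L_j\,\cdot)\to(2\cdot1_\Omega-1)e_3$ in $L^2_{\rm loc}(U)$ for a set $\Omega$ of locally finite perimeter, then
$$\tau\operatorname{Per}(\Omega;U)\le\liminf X(m_j;L_jU)/L_j .$$

*Proof.* (a) Let $V\Subset V'\Subset U$. Cover $L_jV'$ by a grid of squares of fixed side $R$. By (4.2), all but $O_R(L_j)$ of them satisfy $\int|m_j'|^2\le K$. So
$$\limsup_j L_j^{-2}\int_{L_jV'}|m_j'|^2\le C_{V'}/R^2.$$
Let $R\to\infty$ and apply (2.11).

(b) We use the blow-up method of Fonseca and Müller [FM]. Along a subsequence realizing the lower limit, the measures $V\mapsto X(m_j;L_jV)/L_j$ converge weakly-$*$ on $U$ to a measure $\lambda$.

Take a point of the reduced boundary $\partial^*\Omega$ in $U$. After a rigid motion it is the origin, with inner normal $e_2$. Fix $\varepsilon>0$. For all small $r$, the set $\Omega$ differs from $\{x_2>0\}$ inside $S_r$ by area at most $\varepsilon^2r^2$. Put $L=rL_j$. By (a), for large $j$,
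$$D(m_j;S_L)+D(u_0;S_L)+\int_{S_L}|m_j-u_0|^2\le C\varepsilon^2L^2 .$$
Glue $m_j$ on $S_t$ to $u_0$ outside. By averaging, some $t\in[(1-\varepsilon)L,L-4]$ gives $\mathrm{Err}\le C\varepsilon L$. The glued map is a competitor in (5.1), so
$$\tau L\le X(m_j;S_L)+C\varepsilon L.$$
Therefore $\liminf_{r\to0}\lambda(\overline S_r)/r\ge\tau$. Differentiation of measures gives $\lambda\ge\tau\mathcal H^1|_{\partial^*\Omega}$ on $U$, which proves (b). ∎

## 6. Proof of Theorem 2

Let $\Sigma_\rho$ be obtained by gluing $\Sigma$ on $B_{\rho-1}$ to $e_3$ outside. By Lemma 2.1, for large $\rho$,
$$\Sigma_\rho=e_3\ \text{ outside }B_\rho,\qquad N(\Sigma_\rho)=1,\qquad X(\Sigma_\rho)\le e^{-2\rho+o(\rho)}.\tag{6.1}$$

**Upper bound.** Fix $\varepsilon>0$. Choose a competitor $u$ in (5.1) with $X(u;S_L)\le(\tau+\varepsilon)L$. Choose a convex polygon $P\supset B_{1+2\varepsilon}$ of perimeter at most $2\pi(1+3\varepsilon)$.

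Round the corners of $R_nP$ by arcs of radius $2$. Let $b$ be the signed distance to the resulting curve, positive inside. The map $(\sin\vartheta(b)\nabla b,-\cos\vartheta(b))$ is a rotated copy of $u_0$ along each side. Replace it by rotated copies of $u$ on consecutive squares along each side, leaving only a bounded length near each vertex.

This gives a ring $w_n\in\mathcal A$ with
$$X(w_n)\le2\pi(1+3\varepsilon)(\tau+\varepsilon)R_n+O(1),\qquad N(w_n)=O(R_n)=o(n).$$
It equals $e_3$ on a disc of radius $(1+2\varepsilon)R_n-O(1)$.

Let $\rho=\frac{1+\varepsilon}4\log n$. Hexagonal packing places
$$(1+o(1))\frac{\pi(1+2\varepsilon)^2R_n^2}{2\sqrt3\,\rho^2}=(1+o(1))\Big(\frac{1+2\varepsilon}{1+\varepsilon}\Big)^2n$$
disjoint discs of radius $\rho$ in that disc. Insert $\Sigma_\rho$ in exactly $n-N(w_n)$ of them. The charge becomes $n$. By (6.1), the added excess is at most $n^{(1-\varepsilon)/2+o(1)}$. Letting $\varepsilon\to0$, we obtain
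$$\limsup\delta(n)/R_n\le2\pi\tau.\tag{6.2}$$

**Lower bound and shape.** Take any $m_n\in\mathcal A$ of charge $n$ with $X(m_n)\le\delta(n)+1$. Put $\Omega_n=R_n^{-1}\Omega(m_n)$. By (4.3) and (6.2), these sets have bounded perimeter, hence bounded area. Start from an arbitrary subsequence. By Lemma 4.3 we may assume $|\Omega_n|\to v\ge\pi$. By (4.4),
$$\|m_n-\bar m_n\|_{L^2}^2\le Cn=o(R_n^2).\tag{6.3}$$

List the unit grid squares $T_n^i$ in decreasing order of $a_n^i=|\Omega_n\cap T_n^i|$. The Sobolev inequality on each square gives $\sum_i\sqrt{a_n^i}\le C$. Hence $\sum_{i>I}a_n^i\le C/I$, uniformly in $n$.

Pass to a diagonal subsequence along which the relative position of each pair $T_n^i,T_n^{i'}$ is either eventually constant or divergent. Group together the squares that stay at bounded distance. Translating to one square of each group and using $BV$ compactness, we obtain at most countably many limit sets $\Omega^\iota$. The tail bound gives $\sum_\iota|\Omega^\iota|=v$.

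By (6.3), Proposition 5.1(b) applies on large disjoint discs around any finite number of groups. With the isoperimetric inequality, this gives
$$2\pi\tau\ge\liminf\frac{X(m_n)}{R_n}\ge\tau\sum_\iota\operatorname{Per}(\Omega^\iota)\ge2\tau\sum_\iota\sqrt{\pi|\Omega^\iota|}\ge2\tau\sqrt{\pi v}\ge2\pi\tau .$$
So equality holds throughout. Since the initial subsequence was arbitrary,
$$\delta(n)=(2\pi\tau+o(1))R_n.\tag{6.4}$$
This is assertion 1.

Since $\tau>0$, equality also forces $v=\pi$ and exactly one nontrivial limit set, which is a unit disc. No area is lost, so the translated sets converge in $L^1(\mathbb R^2)$. With (6.3), this proves assertion 2. Assertion 3 is contained in Lemma 4.3. ∎

## 7. Proof of Theorem 1

Formula (6.4) excludes splitting into two parts of comparable charge. Two more estimates are needed to exclude the loss of a small part.

**Lemma 7.1.** We have $\delta(n+1)-\delta(n)\to0$ as $n\to+\infty$.

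*Proof.* Take $m_n$ of charge $n$ with $X(m_n)\le\delta(n)+1/n$. Translate a point of the set $Z_n$ from Lemma 4.3 to the origin. Fix a large $\rho$, and glue $e_3$ on $B_\rho$ to $m_n$ outside. Call the result $u_n$.

By (4.5) and (2.11), $\limsup_n\mathrm{Err}\le\varepsilon(\rho)$, where $\varepsilon(\rho)\to0$ as $\rho\to\infty$. By (4.5) and (2.10),
$$\int_{B_\rho}\varphi(y_n)\det\nabla y_n\to1.$$
The bound $|\varphi(y)\det\nabla y|\le C|\nabla m|^2$ holds for every map. So (2.10) gives $N(u_n)=n-1+O(\varepsilon(\rho))+o(1)$. Since the charge is an integer, it equals $n-1$.

Inserting two disjoint copies of $\Sigma_{\rho/3}$ in $B_{\rho-1}$ gives charge $n+1$. Hence
$$\limsup_n\big(\delta(n\pm1)-\delta(n)\big)\le C\varepsilon(\rho)+2X(\Sigma_{\rho/3}).$$
Let $\rho\to\infty$. ∎

**Lemma 7.2.** If $k=k_j\to\infty$ and $n=n_j$ satisfy $k/n\to0$, then $\delta(n+k)\le\delta(n)+o(R_k)$.

*Proof.* We push a long piece of the wall slightly outwards and fill the gap with $k$ reversed skyrmions. It suffices to prove the estimate along a subsequence of any given sequence.

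Take $m=m_j$ of charge $n$ with $X(m)\le\delta(n)+1$. Then $\Omega=\Omega(m)$ satisfies $|\Omega|\ge cR_n^2$ and $\operatorname{Per}(\Omega)\le CR_n$.

*Step 1: a disc crossed by the wall.* Let $L\to\infty$ with $L=o(R_n)$. The function $\phi(x)=|\Omega\cap B_L(x)|/|B_L|$ is continuous and compactly supported. Also
$$\|\phi-1_\Omega\|_{L^1}\le L\operatorname{Per}(\Omega)=o(R_n^2).$$
So $\{\phi>\frac12\}$ has area at least $cR_n^2$, and one of its coordinate projections has measure at least $cR_n$. By the intermediate value theorem, so does the same projection of $\{\phi=\frac12\}$. This level set therefore contains at least $cR_n/L$ points at mutual distances at least $8L$. One of them, $x_0$, satisfies
$$\phi(x_0)=\tfrac12,\qquad X(m;B_{4L}(x_0))\le C_0L.\tag{7.1}$$
The constant $C_0$ does not depend on the choice of the sequence $L$.

By Proposition 5.1(a), the quantity
$$\omega(l)=\sup\big\{L^{-2}D(u;B_{3L}):\ L\ge l,\ u\in\mathcal A,\ X(u;B_{4L})\le C_0L\big\}$$
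tends to $0$ as $l\to\infty$. Now choose $L$ such that $L/R_k\to\infty$, so slowly that $L=o(R_n)$ and $\omega(R_k)L=o(R_k)$. Put $H=|\nabla m|^2+|m'|^2+|m-\bar m|^2$. By (4.3) and (4.4),
$$\int_{B_{2L}(x_0)}H=o(LR_k),\qquad\operatorname{Per}(\Omega;B_{2L}(x_0))\le CL.\tag{7.2}$$

*Step 2: one square on each side of the wall.* Along a subsequence, $(\Omega-x_0)/L$ converges in $L^1(B_2)$ to a set $\Omega_\infty$ that fills half of $B_1$. We may also assume that the measures $V\mapsto X(m;x_0+LV)/L$ converge on $B_4$ to a finite measure $\lambda$.

Almost every point $p$ satisfies $\lambda(B_r(p))=O(r^2)$ as $r\to0$. Choose two such points $p^+,p^-\in B_1$ at which $\Omega_\infty$ has density $1$ and $0$, respectively. Apply a rigid motion to the map and to the cells, so that $x_0+Lp^+=0$ and $x_0+Lp^-=(0,b)$ with $b>0$.

For a small fixed $r>0$, put
$$w=rL,\qquad S^+=(-3w,3w)^2,\qquad S^-=(0,b)+S^+.$$
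By (4.3), at most $C'r^2L$ edges of $\partial\Omega$ meet $S^\pm$ for large $j$, with $C'$ independent of $r$. So we can fix $r$ such that, for large $j$:

- the squares $S^\pm$ are disjoint, and their convex hull lies in $B_{2L}(x_0)$;
- $\Omega$ fills more than $9/10$ of $S^+$ and less than $1/10$ of $S^-$;
- the unit neighbourhood of each coordinate projection of $\partial\Omega\cap S^\pm$ has measure at most $w/100$.

Outside a set of heights of measure $w/100$, the horizontal strip of half-width $1$ in $S^+$ misses $\partial\Omega$. Some vertical chord of $S^+$ misses $\partial\Omega$ as well. These strips and this chord form a connected set covering most of $S^+$, so they lie in $\Omega$. In the same way, the corresponding strips in $S^-$ lie outside $\Omega$.

*Step 3: the construction.* Let $t=10(k\log^2k/w+\log k)$. Then $t=o(R_k)$ and $t=o(w)$. For $\xi\in(0,w)^2$, let $I=(\xi_1,\xi_1+w)$ and
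$$P_1=I\times(\xi_2,\xi_2+t),\qquad P_2=I\times(\xi_2+t,\xi_2+b+t),\qquad P_3=I\times(\xi_2+b,\xi_2+b+t).$$
The rectangle $P_1$ contains $k$ disjoint discs of radius $\log k$, at distance at least $1$ from its boundary. Let $\Sigma^{(k)}$ be a copy of $\Sigma_{\log k}$ on each disc and $e_3$ elsewhere. By (6.1), $N(\Sigma^{(k)})=k$ and $X(\Sigma^{(k)})=o(1)$.

Use Lemma 3.1 to form two maps in $\mathcal A$:

- $u$ is glued from $\Sigma^{(k)}$ on $P_1$, from $m(\cdot-te_2)$ on $P_2$, and from $m$ elsewhere;
- $v$ is glued from $m$ on $P_3$ and from $-e_3$ elsewhere.

Every part of $m$ is used exactly once. So, with $\mathrm{Err}$ the total gluing error,
$$X(u)+X(v)\le X(m)+o(1)+C\,\mathrm{Err},\qquad|N(u)+N(v)-n-k|\le C\,\mathrm{Err}.$$
Since $\delta$ is subadditive and Lipschitz,
$$\delta(n+k)\le\delta(n)+2+C\,\mathrm{Err}.\tag{7.3}$$

*Step 4: the error.* Let $\Gamma$ be the unit neighbourhood of the two vertical segments $\partial I\times(-w,b+2w)$. Let $\Gamma'$ be the unit neighbourhood of the three horizontal segments over $I$ at heights $\xi_2$, $\xi_2+b$ and $\xi_2+b+t$.

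By Step 2, for at least half of all $\xi$ we have $\bar m=e_3$ on the unit neighbourhood of the first horizontal segment, and $\bar m=-e_3$ on those of the other two. For these $\xi$,
$$\mathrm{Err}\le C\Big(t+\int_{\Gamma\cup\Gamma'}H+\int_\Gamma|\bar m-\bar m(\cdot-te_2)|\Big).$$
The term $t$ covers the mismatch on the vertical sides of $P_1$ and $P_3$. The last term comes from the vertical sides of $P_2$.

The average of the right side over $\xi\in(0,w)^2$ is at most
$$C\Big(t+\frac1w\int_{B_{2L}(x_0)}H+\frac tw\operatorname{Per}(\Omega;B_{2L}(x_0))\Big).$$
This is $o(R_k)$ by (7.2), because $w=rL$ with $r$ fixed. So some admissible $\xi$ has $\mathrm{Err}=o(R_k)$, and (7.3) proves the lemma. ∎

**Proof of Theorem 1.** We claim that, for all large $n$,
$$\delta(n)<\delta(k)+\delta(n-k)\qquad\text{for every }k\in\mathbb Z\setminus\{0,n\}.\tag{7.4}$$
Otherwise equality holds for some $n_j\to\infty$ and $k_j\ne0$. By symmetry we may take $k_j\le n_j/2$. Both $n_j$ and $n_j-k_j$ are then at least $n_j/2$, so Lemma 7.1 gives
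$$\delta(k_j)=\delta(n_j)-\delta(n_j-k_j)=o(|k_j|).$$
By (3.2) and (4.1), this forces $k_j\to+\infty$. Pass to a subsequence with $k_j/n_j\to a\in[0,\frac12]$.

If $a=0$, Lemma 7.2 gives $\delta(k_j)=o(R_{k_j})$. This contradicts (6.4), since $\tau>0$. If $a>0$, then (6.4) gives $1=\sqrt a+\sqrt{1-a}$, which is false. This proves (7.4).

Finally, $f(n)=\mu n+o(n)<8\pi n$ for large $n$, so Lemma 3.2 applies. By (7.4), the integer $k$ it provides must equal $n$. Hence $\mathcal E(-n)=f(n)$ is attained. ∎

## 8. Proof of Proposition 3

Let $m\in\mathcal A$ have degree $d\ge2$. Applying (2.8) to $-m$ gives $E(m)=\mu d+X(-m)$. By Lemma 4.1, $X(-m)>0$. Subadditivity gives $\mathcal E(d)\le\mu d$, so $m$ is not a minimizer.

For the second assertion we complete a square, in the spirit of [Me, BRS]. Take $F=\frac\kappa2s(1-\cos\theta)$. Then $F\nu=\frac\kappa2(1+m_3)m'\in W^{1,1}$ and $F'-\kappa s^2=-F/s$. Hence
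$$\begin{aligned}e(m)-2J+2\operatorname{div}(F\nu)&=(M_{11}-M_{22})^2-\kappa(1+m_3)(M_{11}-M_{22})+(M_{12}+M_{21})^2+|m'|^2\\&\ge|m'|^2-\frac{\kappa^2}4(1+m_3)^2.\end{aligned}$$
Integrating and using (2.2), we get
$$E(m)-8\pi N(m)\ge\Big(1-\frac{\kappa^2}{16\pi}\int|\nabla m|^2\Big)\int|m'|^2.\tag{8.1}$$
Suppose that $N(m)=n$ with $1\le n\le(4-\pi\kappa)/(2\kappa^2)$, and that $E(m)\le8\pi n$. By (2.5),
$$\int|\nabla m|^2<D(m)\le\frac{32\pi n}{4-\pi\kappa}\le\frac{16\pi}{\kappa^2}.$$
Then (8.1) gives $E(m)>8\pi n$, a contradiction. So every map of charge $n$ has energy greater than $8\pi n$, while $f(n)\le8\pi n$ by (3.1). ∎
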